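\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newcommand\Z{\mathbb Z}\newcommand\Q{\mathbb Q}\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}\newcommand\F{\mathbb F}\newcommand\A{\mathbf A}
\newcommand\T{\mathbf T}\newcommand\Gm{\mathbb G_m}\newcommand\E{\mathbb E}
\newcommand\hs{\widehat\sigma}\newcommand\bU{\overline U}\newcommand\ZZ{\mathcal Z}
\DeclareMathOperator\Pic{Pic}\DeclareMathOperator\vol{vol}
\DeclareMathOperator\Hom{Hom}\DeclareMathOperator\Ad{Ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Manin's conjecture for solvable homogeneous spaces]{Manin's conjecture for solvable homogeneous spaces with arbitrary stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and equidistribution, for every split smooth projective variety over $\Q$ with a dense orbit under a split connected solvable group. The boundary may have arbitrary singularities. The stabilizers may be disconnected, in which case an explicit thin set is removed. On the universal torsor, disconnected stabilizers lead to sums of power residue symbols twisted by functions on nilmanifolds. We bound these by a multilinear estimate in prime variables.
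\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a split connected solvable linear algebraic group over $\Q$. Let $X$ be a smooth, projective, geometrically integral variety of positive dimension over $\Q$ on which $G$ acts with a dense orbit $X^\circ$. This orbit is affine, so its complement is a union of prime divisors $D_1,\dots,D_m$. We assume throughout that $X$ is \emph{split}, meaning that the $D_i$ are geometrically irreducible. Write $\rho$ for the rank of $\Pic X$, and let $H$ be the height attached to a continuous adelic metric on the anticanonical bundle.

In the form proposed by Peyre \cite{Pey95,Pey03}, Manin's conjecture \cite{FMT} asks for a thin set $\ZZ\subset X(\Q)$ such that
\[
 \#\{x\in X(\Q)\smallsetminus\ZZ : H(x)\le B\}\sim\alpha(X)\tau_H(X(\A))\,B(\log B)^{\rho-1}.
\]
The number $\alpha(X)$ and the measure $\tau_H$ are recalled below. Our main result establishes this, together with equidistribution.

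\begin{theorem}\label{main}
Let $X$ be as above, and let $\ZZ$ be any thin set containing the thin set $\ZZ_0$ defined in Section \ref{sec:torsor}. For every continuous function $g$ on $X(\A)$,
\[
 \lim_{B\to\infty}\frac1{B(\log B)^{\rho-1}}\sum_{\substack{x\in X(\Q)\smallsetminus\ZZ\\H(x)\le B}}g(x)=\alpha(X)\int_{X(\A)}g\,d\tau_H .
\]
If the stabilizers in $X^\circ$ are connected, then $\ZZ_0=X(\Q)\smallsetminus X^\circ(\Q)$.
\end{theorem}

Harmonic analysis has settled the conjecture for flag varieties \cite{FMT}, toric varieties \cite{BT}, compactifications of vector groups \cite{CLT}, two-sided compactifications of unipotent groups \cite{ST}, and many compactifications of $\mathbb G_a\rtimes\Gm$ \cite{TT,Wang}. The closest earlier result is due to Takloo-Bighash, Tanimoto and Tschinkel \cite[Theorem 1]{TTT}. It covers compactifications of a connected solvable group itself, so the stabilizer is trivial. Their boundary has strict normal crossings unless the group is unipotent or a torus. They also treat semisimple groups and a class of spherical spaces with connected reductive stabilizer. Unlike us, they allow number fields and nonsplit groups. For split varieties over $\Q$, Theorem \ref{main} needs no hypothesis on the stabilizer or on the singularities of the boundary.

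\subsection{Disconnected stabilizers}
Among del Pezzo surfaces, the cubic surfaces of types $\mathbf E_6$ and $\mathbf A_5+\mathbf A_1$ are compactifications of quotients of $\mathbb G_a\rtimes\Gm$ by nontrivial finite groups \cite{DL}. They were treated individually in \cite{BBD,BD}, by means of quadratic congruences. The class in Theorem \ref{main} is stable under blowing up smooth, geometrically irreducible, $G$-stable subvarieties, so it contains surfaces of this kind with arbitrarily large Picard rank.

Taking for $G$ a Borel subgroup, the theorem also applies to all split smooth projective spherical varieties. Here the thin set cannot be omitted. This is shown by the Hilbert scheme of two points in the plane \cite{LR}, and the same phenomenon occurs among the spherical Fano threefolds of Blomer, Br\"udern, Derenthal and Gagliardi \cite{BBDG}.

\subsection{Counting on the torsor}
Following Salberger \cite{Sal}, we count integral points on a universal torsor. As in \cite{Pey21,TTT}, we localize all heights at once. The equations $a_1,\dots,a_m$ of the boundary fibre the torsor into orbits of the unipotent radical $U$ of $G$. Averaging over $U(\A)/U(\Q)$, in the manner of \cite{DRS}, replaces the number of points in each fibre by a product of local densities.

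If the stabilizer is disconnected, the density at a prime dividing $a_i$ involves residue symbols of the other $a_j$. In Section \ref{sec:densities} we sum these densities by the method of linked variables \cite{HB,FK}. Quadratic reciprocity could produce further main terms, but the vanishing of a Brauer group excludes them.

The main work is to remove the average. Section \ref{sec:quotient} constructs a quotient $\bU$ of $U$ on which the integral points of a fibre project to essentially one point $h(a)$ of a nilmanifold. We must show that $h(a)$ does not correlate with the residue symbols. These symbols never link two prime factors of the same $a_i$, so they can be absorbed into the coefficients of a multilinear sum over such factors. Section \ref{sec:multilinear} bounds this sum, using the theorem of Green and Tao \cite{GT}. Section \ref{sec:equi} passes from $\bU$ to $U$. That step is related to Hooley's treatment of roots of congruences \cite{Hoo} and to the averaging over first contacts in \cite{TTT}.

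\subsection{Description of the leading constant}
Let $\mathfrak a=\Hom(\Pic X,\R)$, with the Lebesgue measure normalized by $\Hom(\Pic X,\Z)$, and put $\kappa(s)=s(-K_X)$. With $\Lambda\subset\mathfrak a$ the dual of the effective cone,
\[
 \alpha(X)=\frac1{(\rho-1)!}\int_\Lambda e^{-\kappa(s)}ds,\qquad
 \tau_H=\tau_\infty\times\prod_p(1-1/p)^\rho\tau_p,
\]
where $\tau_v$ is the measure on $X(\Q_v)$ defined by the metric. As $X$ is rational, there is no contribution from its Brauer group.

\subsection{More notation}
We write $\A$ for the adeles of $\Q$. For a unipotent group $V$, the quotient $[V]=V(\A)/V(\Q)$ carries its invariant probability measure. Let $\T=\Gm^m$, with standard cocharacters $e_1,\dots,e_m$. Tuples are multiplied coordinatewise, and $|a|=|a_1\cdots a_m|$. For $p$-adic tuples, divisibility statements about $|a|$ refer to $a_1\cdots a_m$. For $A\in\R_{>0}^m$, let $[A]$ be the set of $a\in\Z^m$ with $0<|a_i|\le A_i$. Averages are denoted by $\E$. The letters $C$ and $\delta$ stand for large and small positive constants that may change from line to line. Constants may depend on $X$, the group, the metric and fixed test functions.

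\section{The universal torsor and the exceptional set}\label{sec:torsor}

Write $G=U\rtimes T$. By Rosenlicht \cite{Ros}, $X^\circ$ is the product of a split torus and an affine space. Hence $X$ is rational, and $\Pic X=\Pic X_{\overline\Q}$ is free and generated by the $D_i$. Since $\Pic G=0$, all line bundles are $G$-linearizable. By the Lie--Kolchin theorem, the $D_i$ generate the effective cone. The vector fields induced by $G$ are tangent to the $D_i$, so their top exterior products span a nonzero $G$-module of anticanonical sections vanishing on every $D_i$. An eigenvector gives
\begin{equation}\label{eq:K}
 -K_X=\kappa_1D_1+\dots+\kappa_mD_m,\qquad\kappa_i\ge1.
\end{equation}

Fix line bundles forming a basis of $\Pic X$. The fibre product of their punctured duals is a universal torsor $\pi:Y\to X$ under $T_X=\Hom(\Pic X,\Gm)$. Put $S=T\times T_X$ and $Y^\circ=\pi^{-1}(X^\circ)$. The group $U\rtimes S$ acts on $Y$, and transitively on $Y^\circ$. The canonical sections of the $\mathcal O(D_i)$ define a $U$-invariant map $a=(a_1,\dots,a_m):Y\to\mathbb A^m$, equivariant for a homomorphism $S\to\T$. Let $S_0$ be the kernel of this homomorphism. We denote the fibres of $a$ by $Y_a$, and put $n=\dim Y-m$.

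\begin{lemma}\label{lem:fibres}
The map $S\to\T$ is surjective, and the fibres of $Y^\circ\to\T$ are $U$-orbits. There is an $S$-equivariant section $\iota:\T\to Y^\circ$ over $\Q$. If the stabilizers in $X^\circ$ are connected, so is $S_0$.
\end{lemma}

\begin{proof}
The stabilizers in $Y^\circ$ and $X^\circ$ are isomorphic. Let $S_1$ be the image of the former in $S$. Then $Y^\circ/U$ is a torsor under $S/S_1$. Units on $Y^\circ$ are semi-invariant, so modulo constants they form the character group of $S/S_1$. Since $Y$ has only constant units, the $a_i$ are a basis of this group. Thus $S_1=S_0$, and $a$ identifies $Y^\circ/U$ with $\T$.

The unipotent homogeneous space $Y_1$ has a rational point. A Levi subgroup of its stabilizer in $U\rtimes S_0$ is $U(\Q)$-conjugate to $S_0$. Hence some point of $Y_1(\Q)$ is fixed by $S_0$, and its $S$-orbit gives $\iota$.
\end{proof}

Let $F_i\subset Y$ be the locus where $a_i=0$, $da_i\ne0$, and $a_j\ne0$ for $j\ne i$. It is smooth, geometrically irreducible and $S$-stable. For $J\subset\{1,\dots,m\}\smallsetminus\{i\}$, factor the map $a_J=(a_j)_{j\in J}$ as
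\[
 F_i\longrightarrow Z_{i,J}\longrightarrow\Gm^J,
\]
where $Z_{i,J}$ is the normalization of $\Gm^J$ in $\Q(F_i)$. The torus $S$ acts transitively on $\Gm^J$ and on $Z_{i,J}$. So the second map is finite \'etale, and the first is smooth with geometrically irreducible fibres. In particular, the open subset $Y^{(i)}=Y^\circ\cup F_i$ of $Y$ is smooth and surjective over $\T^{(i)}=\{a\in\mathbb A^m:a_j\ne0\text{ for }j\ne i\}$.

Write $Z_i=Z_{i,J}$ for the largest $J$. Call $a\in\T(\Q)$ \emph{generic} if, for every $i$, the fibre of $Z_i$ over $(a_j)_{j\ne i}$ is irreducible. Then all fibres of the $Z_{i,J}$ over $a_J$ are irreducible, being quotients of these.

The pullback of $Z_i$ to $Y^\circ$ is geometrically irreducible and $T_X$-equivariant, so it descends to a geometrically irreducible finite \'etale cover of $X^\circ$. By Hilbert's irreducibility theorem \cite[\S3.3]{Ser}, the set
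\[
 \ZZ_0=X(\Q)\smallsetminus\{\pi(y):y\in Y^\circ(\Q),\ a(y)\text{ generic}\}
\]
is thin. If $S_0$ is connected, then all these covers have degree one. This proves the last assertion of Theorem \ref{main}.

\begin{lemma}\label{lem:brauer}
Let $(\varepsilon_{ij})$ be a nonzero symmetric $m\times m$ matrix with entries in $\{0,1\}$ and zero diagonal. For some $i$, the function $\prod_ja_j^{\varepsilon_{ij}}$ is not a square in $\overline\Q(F_i)$.
\end{lemma}

\begin{proof}
Consider the sum of quaternion classes $\sum_{i<j}\varepsilon_{ij}(a_i,a_j)$ on $Y^\circ_\C$. It is nonzero, since its pullback under $\iota$ has a nonzero residue along a coordinate hyperplane. Its residue along $F_i$ is the function in the statement. If the lemma failed, purity would give a nonzero $2$-torsion Brauer class on $Y_\C$, and so $H^2(Y(\C),\Z/2)\ne0$.

Since $X$ is rational, $X(\C)$ is simply connected, and $H_2(X(\C),\Z)$ is torsion-free and dual to $\Pic X$. Thus $\pi_2(X(\C))\to\pi_1(T_X(\C))$ is bijective. It follows that $Y(\C)$ is $2$-connected, a contradiction.
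\end{proof}

\section{A quotient of the unipotent radical}\label{sec:quotient}

Let $N\subset U$ be a normal $\Q$-subgroup containing the stabilizers $U_y$ of all geometric points $y\in Y^\circ$. Then $\vartheta_N(y,gy)=gN$ defines a morphism
\[
 \vartheta_N:Y^\circ\times_\T Y^\circ\to U/N .
\]
We call such an $N$ \emph{tame} if $\vartheta_N$ extends to $Y^{(i)}\times_{\T^{(i)}}Y^{(i)}$ for each $i$. The group $U$ is tame. The intersection of two tame subgroups is tame, because $U/(N\cap N')\to U/N\times U/N'$ is a closed immersion. So there is a smallest tame subgroup $E$, and it is $S$-stable by uniqueness.

Put $\bU=U/E$ and $u(y)=\vartheta_E(\iota(a(y)),y)$. Then $u(gy)=gu(y)$ for $g\in U$, and $u(sy)=su(y)s^{-1}$ for $s\in S$. In particular, $u$ is $T_X$-invariant.

\begin{prop}\label{prop:quotient}
The action of $S$ on $\bU$ factors through $\T$. There are $c_i\in\bU(\Q)$ and morphisms $u_i:Y^{(i)}\to\bU$ with
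\begin{equation}\label{eq:coset}
 u(y)=u_i(y)\,a(y)c_ia(y)^{-1}\qquad(y\in Y^\circ).
\end{equation}
They have the following property.
\begin{itemize}
\item[\rm(P)] Let $\zeta$ be a vector in a representation of $\bU\rtimes\T$ whose $\T$-weights lie in the lattice generated by the weights of $\operatorname{Lie}\bU$. If, for every $i$, the vector $c_i\zeta$ has no component of negative $e_i$-weight, then $\zeta$ is invariant.
\end{itemize}
\end{prop}

\begin{proof}
The extension of $\vartheta_E$ is a cocycle for the covering $Y^{(i)}\to\T^{(i)}$. Torsors under $\bU$ over the affine variety $\T^{(i)}$ are trivial, so $\vartheta_E(y,y')=u_i(y')u_i(y)^{-1}$ for some $u_i:Y^{(i)}\to\bU$. Hence $u(y)=u_i(y)c(a(y))$ for a morphism $c:\T\to\bU$, which is unique up to left multiplication by morphisms $\T^{(i)}\to\bU$.

Exactly one choice of $c$ has a logarithm involving only negative powers of $a_i$. This follows by induction along the lower central series, as multiplication by $\exp\xi$ adds $\xi$ to the logarithm modulo the next term. If $c$ is this choice, so is $a\mapsto s^{-1}c(sa)s$ for $s\in S$. Therefore $c(sa)=sc(a)s^{-1}$. Put $c_i=c(1)$.

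In particular, $c$ takes values in the fixed subgroup $\bU^{S_0}$. So the surjective map $Y^\circ\to\bU/\bU^{S_0}$ induced by $u$ extends to each $Y^{(i)}$. Its target is affine, so it extends to $Y$. Being $T_X$-invariant, it descends to the projective variety $X$ and is constant. Thus $S_0$ acts trivially on $\bU$, and \eqref{eq:coset} follows.

In (P), the map $y\mapsto u(y)a(y)\zeta=u_i(y)a(y)c_i\zeta$ is $T_X$-invariant and regular on each $Y^{(i)}$. For the same reason it is constant. As $(u,a)$ is surjective, $\zeta$ is invariant.
\end{proof}

\section{Parameterization of rational points}\label{sec:param}

Give the chosen line bundles $p$-adic metrics with values in $p^\Z$, induced by a model for almost all $p$. Let $\Omega_p\subset Y(\Q_p)$ be the compact open set where all the norms equal one. It is a $T_X(\Z_p)$-torsor over $X(\Q_p)$. Every point of $X(\Q)$ has exactly $2^\rho$ rational lifts in
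\[
 \Omega=Y(\R)\times\prod_p\Omega_p .
\]
We scale the $a_i$ from the outset so that $a(\Omega_p)\subset\Z_p^m$. Choose $R_0$ so large that all the preceding constructions have good reduction, and $\Omega_p=Y(\Z_p)$, for $p>R_0$. Let $n_0$ be an even integer such that the $n_0$-th power map of $\T$ factors through $S\to\T$. We may assume $R_0>n_0$.

The torsor has a nowhere vanishing form $\omega$ of top degree, of weight $-K_X$ under $T_X$. It is unique up to a scalar, hence $U$-invariant and $S$-semi-invariant. The metric defines continuous functions $H_v:Y(\Q_v)\to\R_{>0}$, homogeneous of the same weight, with $H_p=1$ on $\Omega_p$ for almost all $p$. They satisfy $H(\pi(y))=\prod_vH_v(y)$ for $y\in Y(\Q)$, and locally
\begin{equation}\label{eq:tam}
 H_v^{-1}|\omega|_v=\tau_v\times|dt/t|_v ,
\end{equation}
where $dt/t$ is the standard form on $T_X\cong\Gm^\rho$. Indeed, if a local anticanonical section $\eta$ corresponds to the function $\tilde\eta$ on $Y$, take $\omega=\tilde\eta\,\eta^{-1}\wedge dt/t$ and $H_v=|\tilde\eta|_v/\|\eta\|_v$.

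For $a\in(\Z_p\smallsetminus\{0\})^m$, define the local density
\[
 \sigma_p(a)=\int_{\Omega_p\cap Y_a}|\omega_a|_p,\qquad\omega_a=\omega/(da_1\wedge\dots\wedge da_m),
\]
and let $\sigma=\prod_p\sigma_p$. Because of the action of $S$, each $\sigma_p$ is invariant under an open subgroup of $\T(\Z_p)$, which contains the $n_0$-th powers if $p>R_0$. We shall use the majorant
\[
 \hs(a)=\prod_{p\mid|a|}\hs_p(a),\qquad\hs_p(a)=n_0^m\Big(1+\max_{t\in\T(\Z_p)}\sigma_p(ta)\Big).
\]

\begin{lemma}\label{lem:local}
After enlarging $R_0$, the following hold.
\begin{enumerate}
\item If $p>R_0$ and $p\nmid|a|$, then $\sigma_p(a)=1$.
\item If $p>R_0$, $p\mid a_i$ and $p^2\nmid|a|$, then $\Omega_p\cap Y_a\subset Y^{(i)}(\Z_p)$ and
\[
 \sigma_p(a)=p^{-n}\#\{y\in F_i(\F_p):a_j(y)\equiv a_j\text{ for }j\ne i\}\ll1 .
\]
\item For all $p$, with $k\in\Z_{\ge0}^m$ and $\|k\|=k_1+\dots+k_m$,
\[
 \sum_{\|k\|\ge2}\hs_p(p^{k_1},\dots,p^{k_m})^{1+\delta}p^{-(1-\delta)\|k\|}\ll p^{-3/2}.
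\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the reduced fibre is a homogeneous space of $U$ with connected stabilizer, so it has $p^n$ points.

Put $f=a_1\cdots a_m$. Stratify the singular locus of $f=0$ by smooth varieties. For large $p$, each of its $\F_p$-points then lifts to a $\Z_p$-point where $f$ and $df$ vanish. Hence $p^2\mid f$ on the corresponding residue disc. This gives the inclusion in (2), and the formula follows from smoothness.

Since $f$ is reduced, the set $\{p^2\mid f\}\subset\Omega_p$ has volume $O(p^{-2})$. The multiplicities of $f$ and of its reductions are bounded. Weierstrass preparation therefore gives $\vol\{p^l\mid f\}\ll p^{1-\delta_0l}$ for some $\delta_0>0$. By invariance under a subgroup of bounded index, $\|k\|=l\ge2$ implies
\[
 \hs_p(p^{k_1},\dots,p^{k_m})p^{-l}\ll p^{-l}+\min\{p^{-2},p^{1-\delta_0l}\}.
\]
This proves (3).
\end{proof}

In case (2) we may write
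\begin{equation}\label{eq:expand}
 \sigma_p(a)=\sum_\psi c_{p,i}(\psi)\prod_{j\ne i}\psi_j(a_j),\qquad c_{p,i}(\psi)\ll1,
\end{equation}
where the $\psi_j$ run over characters modulo $p$ of order dividing $n_0$. By Lang--Weil, $c_{p,i}(1)=1+O(p^{-1/2})$. Consequently $\vol\Omega_p=\int\sigma_p=1+O(p^{-3/2})$, and $\prod_v|\omega|_v$ is a Radon measure on $\Omega$. We denote it by $\omega$ too.

For $s\in\mathfrak a$, let $e^s\in T_X(\R)$ be its exponential, and put $A_i=e^{s(D_i)}$. For $f\in C_c(\Omega)$, extended by zero, and $\varphi\in C([U])$, define
\[
 \mu_s^h(f)=e^{-\kappa(s)}\sum_{y\in Y^\circ(\Q)}f(e^{-s}hy),\qquad
 \lambda_s(f\otimes\varphi)=\int_{[U]}\mu_s^h(f)\varphi(h)\,dh .
\]
Our aim is to find the limit of $\mu_s=\mu_s^1$.

The sets $Y_a(\Q)$ and $Y_a(\A)$ are the orbits of $\iota(a)$ under $U(\Q)$ and $U(\A)$, and unipotent groups have Tamagawa number one. So if $\varphi$ factors through $[\bU]$, unfolding and rescaling by $e^s$ give
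\begin{equation}\label{eq:unfold}
 \lambda_s(f\otimes\varphi)=\frac1{|A|}\sum_{a\in(\Z\smallsetminus\{0\})^m}\int_{Y_{a/A}(\R)\times\prod_p(\Omega_p\cap Y_a)}f(y)\varphi(u(y)),
\end{equation}
where the integrals use the fibre measures.

\section{Sums of local densities}\label{sec:densities}

We begin with a bilinear estimate. The use of H\"older's inequality is standard; compare \cite[\S21]{FI}.

\begin{lemma}\label{lem:bilinear}
Let $n_1,n_2$ divide $n_0$, with $(n_1,n_2)\ne(1,1),(2,2)$. Let $(p,\psi)$ run over primes $n_0<p\le P$ and characters modulo $p$ of order $n_1$. Let $(\ell,\psi')$ run similarly, with $\ell\le P'$ and order $n_2$. For coefficients bounded by one,
\[
 \sum\alpha_{p,\psi}\beta_{\ell,\psi'}\,\psi(\ell)\psi'(p)\ll PP'\min\{P,P'\}^{-\delta}.
\]
\end{lemma}

\begin{proof}
By symmetry, assume $P\ge P'$. Each $\psi$ is the residue symbol $(\cdot/\mathfrak p)_{n_1}$ for a unique prime $\mathfrak p$ of norm $p$ in $\Q(\mu_{n_1})$. Thus $\psi(\ell)\psi'(p)=\chi(\mathfrak p)$, where
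\[
 \chi(\mathfrak b)=\chi_{\ell,\psi'}(\mathfrak b)=(\ell/\mathfrak b)_{n_1}\psi'(\mathrm N\mathfrak b)
\]
is a ray class character modulo a bounded power of $n_0\ell$.

We claim that $\chi$ ramifies at some prime above $\ell$. Its first factor has order $n_1$ on inertia at every such prime. Conjugating $\mathfrak b$ inverts the first factor and preserves the second. So if $\chi$ were unramified above $\ell$, the square of the first factor would be too. Then $n_1\le2$, the field is $\Q$, and comparing orders on inertia gives $n_2=n_1$. This case was excluded.

Hence characters $\chi,\chi'$ belonging to different primes $\ell$ are distinct, and Landau's estimate gives $\sum_{\mathrm N\mathfrak b\le x}\chi\overline{\chi'}(\mathfrak b)\ll P'^Cx^{1-\delta}$. By H\"older's inequality, the $k$-th power of our sum is
\[
 \ll_kP'^{k-1}\sum_{\mathrm N\mathfrak b\le P^k}\Big|\sum_\chi\epsilon_\chi\chi(\mathfrak b)\Big|
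 \ll P'^{k-1}P^{k/2}\big(P'P^k+P'^{C+2}P^{k(1-\delta)}\big)^{1/2},
\]
for some $|\epsilon_\chi|\le1$. For large fixed $k$, this is $\ll P^kP'^{k-1/2}$.
\end{proof}

Call a weight $w=\prod_pw_p$ \emph{admissible} if the following holds for some fixed $R\ge R_0$. For $p\le R$, the function $w_p$ is $O(1+\sigma_p)$ and invariant under an open subgroup of $\T(\Z_p)$. Moreover, either $w_p=\sigma_p$ for all $p>R$, or $w_p=\sigma_p1_{p^2\nmid|a|}$ for all $p>R$.

For fixed $t\in(\Z\smallsetminus\{0\})^m$ and tuples $b$ coprime to $R!|t|$, Fourier expansion gives
\begin{equation}\label{eq:separate}
 \prod_{p\mid R!|t|}w_p(tb)=\sum_\chi c_\chi(t)\prod_j\chi_j(b_j),\qquad\sum_\chi|c_\chi(t)|\ll\hs(t),
\end{equation}
with Dirichlet characters $\chi_j$.

\begin{prop}\label{prop:densities}
Let $L\to\infty$ and $1\le A_i\le e^L$.
\begin{enumerate}
\item The sum of $\sigma(a)$ over the generic $a\in[A]$ is $O(|A|(\log L)^C)$.
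\end{enumerate}
Suppose also that all $A_i\ge\exp(L^{1/3})$, and let $w$ be admissible.
\begin{enumerate}\setcounter{enumi}{1}
\item For each product of intervals $\mathcal B\subset\prod_i[-A_i,A_i]$,
\[
 \sum_{a\in\mathcal B\cap[A]}w(a)=\vol(\mathcal B)\prod_p\int_{\Z_p^m}w_p+o(|A|).
\]
\item If $\mathcal A=\prod_i\mathcal A_i\subset[A]$ has $O(|A|L^{-\epsilon})$ elements, with $\epsilon>0$ fixed, then $\sum_{a\in\mathcal A}|w(a)|=o(|A|)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $z=L^{C_1}$, with $C_1$ a large constant, and $z_1=\exp((\log L)^3)$. Call a prime \emph{large} if it exceeds $z$, and an integer \emph{smooth} if it has no large prime factor. Write $a=a^\flat a^\sharp$, where $a^\flat$ is smooth and $a^\sharp$ is positive and composed of large primes. Let $w^\flat=\prod_{p\le z}w_p$, and let $q(a)$ be the squarefull part of $|a|$. Comparing with Euler products and using Lemma \ref{lem:local}, we obtain
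\begin{align}
 \sum_{a\in[A]}\hs(a)^{1+\delta}q(a)^\delta|a^\flat|^{1/\log z}|a|^{-1}&\ll L^C,\label{eq:M1}\\
 \sum_{d\text{ smooth}}\hs(d)^{1+\delta}|d|^{-1+1/\log z}&\ll(\log L)^C,\label{eq:M2}
\end{align}
with $C$ and $\delta$ independent of $C_1$. Let $\mathcal G=\{a:q(a)\le z,\ |a^\flat|\le z_1\}$. By \eqref{eq:M1}, the sum of $\hs$ over $[A]\smallsetminus\mathcal G$ is $O(|A|/L)$. On $\mathcal G$, the number $|a^\sharp|$ is squarefree.

\emph{Linked primes.} Partition $\{1,\dots,m\}=I\sqcup J$. Let $\mathcal A=\mathcal A_J\times\prod_{i\in I}\mathcal A_i\subset[A]$, where $\mathcal A_J$ consists of smooth tuples and the $\mathcal A_i$ contain no smooth integers. In $\sum_{\mathcal A\cap\mathcal G}w(a)$, expand the factor at each large prime by \eqref{eq:expand}. In each resulting term, a large prime $p\mid a_i$ has a \emph{colour}, consisting of $i$ and the orders of its characters $\psi_{p,j}$. Say that $p\mid a_i$ and $\ell\mid a_j$ are \emph{linked} if $i\ne j$ and the orders of $(\psi_{p,j},\psi_{\ell,i})$ are neither $(1,1)$ nor $(2,2)$.

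Sort the terms by the set of colours that occur. Suppose that this set contains two linked colours, and let $p,\ell$ be the largest primes of these colours. Fix the tuple $t$ obtained from $a$ by removing $p$ and $\ell$, together with the characters at its large primes. Expand $w^\flat$ by \eqref{eq:separate}. All remaining factors and conditions then separate in $p$ and $\ell$, except for $\psi_{p,j}(\ell)\psi_{\ell,i}(p)$, which vanishes if $p=\ell$. By Lemma \ref{lem:bilinear} and \eqref{eq:M1}, these terms contribute
\[
 \ll z^{-\delta}\sum_{t\in[A]}\hs(t)\frac{A_iA_j}{|t_it_j|}\ll|A|/L .
\]

Every $a_i$ with $i\in I$ has a large prime factor. So a term without linked primes determines a symmetric matrix $(\varepsilon_{ij})_{i,j\in I}$ over $\{0,1\}$, with zero diagonal, such that $\psi_{p,j}=(\cdot/p)^{\varepsilon_{ij}}$ for all large $p\mid a_i$ and $j\in I\smallsetminus\{i\}$. Let $\sigma_p^\varepsilon$ be the part of \eqref{eq:expand} with these characters. Then
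\begin{equation}\label{eq:unlinked}
 \sum_{a\in\mathcal A}w(a)=\sum_\varepsilon\sum_{a\in\mathcal A\cap\mathcal G}w^\flat(a)\prod_{p\mid|a^\sharp|}\sigma_p^\varepsilon(a)+O(|A|/L).
\end{equation}
Here $\sigma_p^0$ is the average of $\sigma_p$ over the unit coordinates $a_j$, $j\in I\smallsetminus\{i\}$. Since $\sigma_p\ge0$, we have $|\sigma_p^\varepsilon|\le\sigma_p^0$.

\emph{Proof of} (1). For each $J$, let $\mathcal A_J$ consist of the smooth $a_J$ with $|a_J|\le z_1$ over which the fibre of $Z_{i,J}$ is the spectrum of a field $k_i$, for every $i\in I$. Take the $\mathcal A_i$ maximal. These sets $\mathcal A$ cover the generic points of $[A]\cap\mathcal G$.

Let $r_i(x)$ count the ideals of norm $x$ in $k_i$. By Lemma \ref{lem:local} and Lang--Weil, $\sigma_p^0=r_i(p)(1+O(p^{-1/2}))$ for large $p\mid a_i$. As there are $O(L)$ large prime factors, the product in \eqref{eq:unlinked} is $O(\prod_ir_i(a_i^\sharp))$.

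The field $k_i$ has bounded degree and is unramified outside $R_0!|a_J|$. So its absolute discriminant $\Delta$ satisfies $\log\Delta\ll\log z_1$. For all $x\ge1$, we have $\sum_{l\le x}r_i(l)\ll x(\log3\Delta)^C$. For $x\le\Delta^C$ this follows by comparison with a divisor function. For larger $x$ it follows from Landau's ideal theorem and his bound for the residue of the zeta function. Summing first over $a^\sharp$, and then over $a^\flat$ by \eqref{eq:M2}, proves (1).

\emph{Proof of} (2) \emph{and} (3). The points of $\mathcal G$ with a smooth coordinate now have density $O(z_1\exp(-L^{1/3}))$. By H\"older's inequality and \eqref{eq:M1} they are negligible, so we may take $J=\emptyset$. Then $\sigma_p^0=1+O(p^{-1/2})$. If $\varepsilon\ne0$, choose $i$ as in Lemma \ref{lem:brauer}. Lang--Weil on the corresponding double cover of $F_i$ gives $\sigma_p^\varepsilon\ll p^{-1/2}$ for large $p\mid a_i$. Therefore, for every product set $\mathcal A\subset[A]$,
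\[
 \sum_{a\in\mathcal A}w(a)=\sum_{a\in\mathcal A}w^\flat(a)+O(|A|/L).
\]
By \eqref{eq:M2}, $\sum_{[A]}|w^\flat|^{1+\delta}\ll|A|(\log L)^C$. Since $|w|$ is admissible, H\"older's inequality gives (3).

For (2), write $w_p=1+(w_p-1)$ for $R<p\le z$, multiply out, and sort by valuations at the primes up to $R$ and at those where $w_p-1$ was chosen. This gives $w^\flat=\sum_dw_d$, where $d$ runs over positive smooth tuples, $w_d(a)\ll\hs(d)1_{d\mid a}$, and $w_d$ has period $O(|d|^2)$. By \eqref{eq:M2}, the terms with $|d|>z_1$ are negligible in both the sum and the integral. By periodicity, the others sum to $\vol(\mathcal B)\sum_d\int w_d$, with error $O(|A|z_1^C/\min A_i)$. Finally, $\prod_{p>z}\int w_p\to1$.
\end{proof}

We say that $s\in\mathfrak a$ is \emph{interior} if $L^{1/2}\le s(D_i)\le L/2$ for all $i$. Limits over interior $s$ are taken uniformly as $L\to\infty$.

\begin{lemma}\label{lem:average}
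Let $f\in C_c(\Omega)$. For interior $s$, we have $\lambda_s(f\otimes1)\to\omega(f)$. For any $s$ with all $s(D_i)\le L/2$, the points $y$ with $a(y)$ generic contribute $O((\log L)^C)$ to $\mu_s(f)$.
\end{lemma}

\begin{proof}
Let $\mathcal C\subset Y(\R)$ be compact, and let $\mathcal C_k$ be its part where $2^{-k_i-1}<|a_i|\le2^{-k_i}$. It is empty unless all $k_i\ge-C$. Write $\|k\|=\sum k_i$. Enlarging $\mathcal C_k$ by a fixed compact neighbourhood of $1$ in $S(\R)$ gives a set of volume $O(2^{-\delta\|k\|})$, by Weierstrass preparation. So the fibres of $\mathcal C_k$ have volume $O(2^{(1-\delta)\|k\|})$. By \eqref{eq:unfold}, the contribution of $\mathcal C_k$ to $\lambda_s(f\otimes1)$ is
\begin{equation}\label{eq:dyadic}
 \ll2^{-\delta\|k\|}\,|A'|^{-1}\sum_{a\in[A']}\sigma(a),\qquad A_i'=2^{-k_i}A_i .
\end{equation}
The average here is always $O(L^C)$. It is $O(1)$ if $s$ is interior and $\|k\|\le L^{1/3}$. Thus large $k$ contribute arbitrarily little to the limit.

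It suffices to treat $f=f_\infty\prod_{p\le R}f_p$, with $f_\infty$ supported in $Y^\circ(\R)$ and the $f_p$ locally constant. The real fibre integral is then continuous and compactly supported on $\T(\R)$, and the others form an admissible weight. Proposition \ref{prop:densities}(2) gives the limit.

For the second assertion, take a small compact neighbourhood $\mathcal U$ of $1$ in $U(\A)$ that preserves $\Omega$. Choose $0\le f_1\in C_c(\Omega)$ with $|f(y)|\le f_1(hy)$ for $h\in\mathcal U$. Integration over $\mathcal U$ gives $\mu_s(|f|)\ll\lambda_s(f_1\otimes1)$, and this holds for each fibre separately. Now sum \eqref{eq:dyadic}, restricted to generic $a$, using Proposition \ref{prop:densities}(1).
\end{proof}

\section{Multilinear sums on nilmanifolds}\label{sec:multilinear}

In this section, $U$ is any unipotent $\Q$-group with an action of $\T$ and elements $c_1,\dots,c_m\in U(\Q)$ satisfying (P). This property passes to quotients by $\T$-stable normal subgroups.

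Fix a basis of weight vectors of $\mathfrak u=\operatorname{Lie}U$. For all multiples $M$ of a suitable fixed integer, $K(M)=\exp(M\mathfrak u(\widehat\Z))$ and $\Gamma(M)=\exp(M\mathfrak u(\Z))$ are groups. For large $p$, so is $K_p=\exp\mathfrak u(\Z_p)$, and it contains the $c_i$. Strong approximation identifies $K(M)\backslash[U]$ with $U(\R)/\Gamma(M)$, which has a fundamental domain with coordinates $O(M^C)$.

A function $\varphi$ on $[U]$ has \emph{complexity at most $Q$} if it is left invariant under some $K(M)$ with $M\le Q$, is bounded by $Q$, and satisfies
\[
 |\varphi(\exp(\xi)h)-\varphi(h)|\le Q|\xi|\qquad(\xi\in\mathfrak u(\R)).
\]
For a normal subgroup $N$, let $\varphi^N(h)=\int_{[N]}\varphi(hg)\,dg$. This is the orthogonal projection to functions on $[U/N]$. Such projections, products, and conjugation by elements of $\T(\Q)$ of height at most $Q$ increase complexity at most polynomially.

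A \emph{datum of size $L$} is a pair $(t,\gamma)\in\T(\Q)\times U(\A)$ with the following properties: $\gamma_\infty=1$, each $\gamma_p$ lies in $\{1,c_1,\dots,c_m\}$, and both the height of $t$ and $\prod_{\gamma_p\ne1}p$ are at most $e^L$. It defines the point $h=t\gamma t^{-1}$. A prime $b$ is \emph{free} if $\gamma_b=1$ and $t\in\T(\Z_b)$. To \emph{insert $b$ with type $i$} means to replace $t$ by $te_i(b)$ and $\gamma_b$ by $c_i$.

Given types $i_1,\dots,i_k$ and widely separated sizes $P_1,\dots,P_k$, let $\mathbf b=(b_\nu)$ run over tuples of free primes $b_\nu\in[P_\nu,2P_\nu)$. Let $h(\mathbf b)$ be the point obtained by inserting them with these types. A function $w(\mathbf b)$ with $|w|\le1$ is \emph{separable} if, for any two variables $b,q$ of the same type and fixed values of the others, it has the form $w_1(b)w_2(q)$ with $|w_1|,|w_2|\le1$.

\begin{prop}\label{prop:multi}
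There are types $i_1,\dots,i_k$ and $c>0$ with the following property. Let $L$ be large, take a datum of size $L$, and suppose that
\[
 P_1\le e^L,\qquad P_{\nu+1}\le P_\nu^c,\qquad L\le P_k^c .
\]
If $w$ is separable and $\varphi$ has mean zero and complexity at most $P_k^c$, then
\[
 |\E_{\mathbf b}\,w(\mathbf b)\varphi(h(\mathbf b))|\le P_k^{-c}.
\]
\end{prop}

Only $O(L)$ primes are not free, so $b_\nu$ takes $\gg P_\nu/\log P_\nu$ values.

\subsection{Polynomial orbits}
We use \cite[Theorem 2.9]{GT} in the following form, where the smoothness norm has been converted to monomial coefficients as in \cite[Lemma 3.2]{GTM}.

\begin{lemma}[Green--Tao]\label{lem:GT}
Fix a unipotent $\Q$-group $V$, a basis of its Lie algebra $\mathfrak v$, and a degree $l$. Let $F$ be a function on $V(\R)/\Gamma(M)$ of mean zero and complexity at most $Q$, with $M\le Q$. If $\xi_j\in\mathfrak v(\R)$ and
\[
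 \Big|\E_{1\le x\le P}F\big(\exp(x\xi_1+\dots+x^l\xi_l)\big)\Big|\ge1/Q,
\]
then there is a nonzero Lie homomorphism $\eta:\mathfrak v\to\Q$, with integer coefficients $O(Q^C)$, such that $\|\eta(\xi_j)\|_{\R/\Z}\ll Q^CP^{-j}$ for all $j$.
\end{lemma}

\begin{lemma}\label{lem:hecke}
Let $\xi$ be a basis vector of $\mathfrak u$, and $N$ the smallest normal subgroup whose Lie algebra $\mathfrak n$ contains $\xi$. Put $\Pi_p\varphi(h)=\int_{\Z_p}\varphi(\exp(x\xi/p)h)\,dx$. If $\varphi$ has complexity at most $Q$ and $p>Q$, then
\[
 \|\Pi_p\varphi-\varphi^N\|_2\ll Q^Cp^{-\delta}.
\]
\end{lemma}

\begin{proof}
We may assume $\varphi^N=0$. Put $Q'=p^{\delta_1}$, with $\delta_1$ small and fixed. The assertion is trivial unless $Q^C\le Q'$. Write $h=(g,k)$, with $g$ in the real fundamental domain and $k\in K(M)$. Choose $\xi'\in M\mathfrak n(\Z)$ very close to $\Ad(k_p^{-1})\xi$ at $p$. Moving the rational element $\exp(x\xi'/p)$ to the real place gives
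\[
 \Pi_p\varphi(h)=\E_{1\le x\le p^2}\,\varphi(g\exp(-x\xi'/p)).
\]
If this exceeds $1/Q'$ in modulus, Lemma \ref{lem:GT} for $N$ provides $\eta\ne0$ with coefficients $O(Q'^C)$ and $\|\eta(\xi')/p\|_{\R/\Z}<1/p$. Thus $\eta(\Ad(k_p^{-1})\xi)\equiv0\bmod p$.

The conjugates of $\xi$ span $\mathfrak n$, so the left side is a nonzero polynomial in $k_p$. It has bounded degree and height $O(Q'^C)$, so it stays nonzero modulo $p$. The congruence therefore has probability $O(1/p)$. Summing over $\eta$ gives $\|\Pi_p\varphi\|_2\ll1/Q'+Q'^Cp^{-1/2}$.
\end{proof}

We prove Proposition \ref{prop:multi} by induction on $\dim U$, the case $U=1$ being trivial. It suffices to find a nontrivial $\T$-stable normal subgroup $N$ and a list of types that works when $\varphi^N=0$. Indeed, we can concatenate this list with the one for $U/N$ and write $\varphi=\varphi^N+(\varphi-\varphi^N)$. For each summand, the unused variables are fixed and absorbed into a datum of size $O(L)$.

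From now on, $|\varphi|\le1$, and $Q$ bounds its complexity. The constants $C$ and $\delta$ do not depend on $c$, which is chosen last. Once a type $i$ is selected, we write $x\cdot h=e_i(x)he_i(x)^{-1}$.

\subsection{Nonnegative weights}
Suppose first that, for some $i$, the weights of $e_i$ on $\mathfrak u$ are nonnegative and not all zero. Then $U=V\rtimes U_0$, where $V$ corresponds to the positive weights and $U_0$ to weight zero. Take $N=V$.

The group $U\rtimes\T$ acts affinely on $V/[V,V]$. Let $W$ be the space of affine functions on $V/[V,V]$, of dimension $d\ge2$. Choose a stable complete flag $W_1\subset\dots\subset W_d$, with $W_1$ the constants, and an adapted basis of weight vectors beginning with $1$. Our variables, in decreasing order of size, are:
\begin{itemize}
\item a prime $b$ of type $i$ and size $P$;
\item blocks numbered $2,\dots,d$, each containing one prime of every type;
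\item a prime $q$ of type $i$ and size $P'$.
\end{itemize}
Let $Q_1=P^{1/2}$, and let $Q_j$ be the square root of the smallest size in block $j$. Let $h$ be the point obtained by inserting only the primes in the blocks. Call it \emph{$j$-bad} if there is a nonzero $\zeta\in W_j(\Q)$ with
\begin{equation}\label{eq:bad}
 h_p\zeta\in W(\Z_p)\text{ for all }p,\qquad|\zeta|\le Q_j,\qquad|\zeta(0)|\le Q_j/P .
\end{equation}

\begin{lemma}\label{lem:bad}
The proportion of $d$-bad points is $O(1/Q_d)$.
\end{lemma}

\begin{proof}
For $\zeta\in W_j$, let $x(\zeta)$ be its $j$-th coordinate. This is $U$-invariant, so it is an integer if \eqref{eq:bad} holds. In particular, no point is $1$-bad.

Let $j\ge2$ and fix all blocks except the $j$-th. Suppose that a proportion greater than $1/Q_j$ of the resulting points are $j$-bad, and that one of them, $h=t\gamma t^{-1}$ with vector $\zeta$, is not $(j-1)$-bad. It suffices to derive a contradiction. Note that $x(\zeta)\ne0$.

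Let $h'=t'\gamma't'^{-1}$ be another of these $j$-bad points, with vector $\zeta'$. Put $\zeta''=Dtt'^{-1}\zeta'$, where $D$ is a large fixed power of the product of the primes in the two blocks. Then
\[
 h\zeta''=D\,(t\gamma\gamma'^{-1}t'^{-1})\,h'\zeta'
\]
is integral at every prime. Also $|\zeta''|\ll D^CQ_j$ and $\zeta''(0)=D\zeta'(0)$. For small $c$, the vector $x(\zeta'')\zeta-x(\zeta)\zeta''\in W_{j-1}$ therefore satisfies \eqref{eq:bad} with $Q_{j-1}$. So it is zero.

Thus all the vectors $t'^{-1}\zeta'$ are multiples of a single $\zeta_0$ with $x(\zeta_0)=1$. By \eqref{eq:bad}, $\zeta_0$ has height $e^{O(L)}$. Let $\beta$ be the weight of $W_j/W_{j-1}$, and let $\ell$ be the prime of type $l$ in the $j$-th block of $h'$. Then
\[
 h'_\ell\zeta'=x(\zeta')\,\beta(t')^{-1}t'c_l\zeta_0
\]
is $\ell$-integral, and $0<|x(\zeta')|\le Q_j<\ell$. Hence $\ell$ divides the numerator of every coordinate of $c_l\zeta_0$ that has negative $e_l$-weight in $W_j\otimes\beta^{-1}$.

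As $h'$ varies, $\ell$ runs through at least a proportion $1/Q_j$ of its range. This is more than $L^2$ primes, so these coordinates vanish. That holds for every type $l$. By (P), $\zeta_0$ is $U$-invariant, hence a constant function. This contradicts $x(\zeta_0)=1$.
\end{proof}

Fix $h$ that is not $d$-bad. Since the weights are nonnegative, conjugation by $e_i(x)$, for a positive integer $x$, maps $K(M)$ and each $K_p$ into themselves. As $\varphi$ is $K_bK_q$-invariant, its value after inserting $b$ and $q$ is $\varphi(bq\cdot h)$.

Multiplying $M$ by a constant, we may assume that $K(M)$ preserves $W(\widehat\Z)$. Write $h\in K(M)g\,U(\Q)$, with $g\in U(\R)$ in the fundamental domain. Since $h_\infty=1$, the element $g$ is rational, and $h_pg$ lies in the $p$-component of $K(M)$ for all $p$. Write $g=g_0\exp(\sum_j\xi_j)$, where $g_0\in U_0(\R)$ and $\xi_j$ has $e_i$-weight $j\ge1$. Then
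\[
 \varphi(x\cdot h)=F\Big(\exp\sum_jx^j\xi_j\Big),\qquad F(v)=\varphi(g_0v).
\]
The function $F$ on $V(\R)/(V\cap\Gamma(M))$ has mean zero and complexity $O(Q^C)$. By Cauchy--Schwarz, and extending $b$ to all integers,
\begin{equation}\label{eq:typeII}
 |\E_{b,q}w_1(b)w_2(q)\varphi(bq\cdot h)|^2\ll L\,\E_{q,q'}\Big|\E_{x\le2P}\,\varphi(xq\cdot h)\overline{\varphi(xq'\cdot h)}\Big|.
\end{equation}

As in \cite{GTM}, we apply Lemma \ref{lem:GT} to $V\times V$. Suppose that $q\ne q'$ and that the inner average exceeds $P'^{-\delta}$. For small $\delta$ we get homomorphisms $(\eta,\eta')\ne0$, with coefficients smaller than $P'$, such that
\[
 \|q^j\eta(\xi_j)+q'^j\eta'(\xi_j)\|_{\R/\Z}\le P'/P\quad\text{for all }j.
\]
Since $q,q'\ge P'$ are distinct primes, $q^j\eta+q'^j\eta'$ is nonzero on the space of weight $j$, for some $j$. Extend its restriction by zero on the other weight spaces. This gives a nonzero linear form $\eta^*$ on $V/[V,V]$, with integer coefficients $O(P'^C)$.

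Let $r$ be the integer nearest to $\eta^*(\xi_j)$, and put $\zeta=g(\eta^*+r)\in W(\Q)$. Then every $h_p\zeta$ is integral, $|\zeta|\ll P'^C$, and $\zeta(0)=r-\eta^*(\xi_j)$. So $h$ is $d$-bad, a contradiction.

Hence \eqref{eq:typeII} is $O(LP'^{-\delta})$. Together with Lemma \ref{lem:bad}, this settles the first case.

\subsection{Negative weights}
Now suppose that every $e_i$ which acts nontrivially has a negative weight. Some $e_i$ does act nontrivially, as otherwise (P), applied to a faithful representation, would give $U=1$. Let $Z\cong\mathbb G_a$ be a $\T$-stable central subgroup, of weight $\chi\in\Z^m$. If $\chi\ne0$, then (P), applied to the character $-\chi$, shows that some $\chi_i>0$.

In either case we can choose $i$ with $\chi_i\ge0$ and a basis vector $\xi$ of negative $e_i$-weight. Let $N$ be as in Lemma \ref{lem:hecke}. It is $\T$-stable. Our variables are the list $\mathbf b'$ for $U/Z$, followed by two primes $b,q$ of type $i$ and sizes $P,P'$.

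We shall prove the bound $O(Q^CP'^{-\delta})$ when $\varphi^N=0$ and $Z(\A)$ acts on $\varphi$ by a character. This suffices. Indeed, Fej\'er summation along $Z$ approximates any $\varphi$ with $\varphi^N=0$, to within $O(Q^CQ'^{-1/2})$, by $O(Q')$ such functions of no greater complexity. We take $Q'$ to be a small power of $P'$.

By Cauchy--Schwarz in $b$, it is enough to bound
\[
 \E_{\mathbf b'}\big|\E_b\,\varphi(h(\mathbf b',b,q))\overline{\varphi(h(\mathbf b',b,q'))}\big|
\]
for fixed $q\ne q'$. Insert $\mathbf b'$ into the datum. Then, without changing $t$, set $\gamma_p=c_i$ for $p=q,q'$ and for all $p$ in the range of $b$. Call the resulting point $h$. Its components at these primes lie in $K_p$. So our average is
\begin{equation}\label{eq:goal}
 \E_{\mathbf b'}|\E_b\,\Phi(b\cdot h)|,\qquad\Phi(h)=\varphi(q\cdot h)\overline{\varphi(q'\cdot h)}.
\end{equation}

Put $r=\chi_i+1$. Let $F$ be a function on $[U/Z]$ of complexity $O(P^C)$ that is $K_b$-invariant for all but at most $2r$ primes $b$ in the range. Then $F(h)$ can be computed from a datum of size $O(L)$. So for small $c$, the induction hypothesis gives
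\begin{equation}\label{eq:base}
 \E_{\mathbf b'}F(h)=\int F+O(P^{-r}).
\end{equation}
We decompose
\[
 \Phi(b\cdot h)=\Psi_b(h)+\Delta_b(h),\qquad\Psi_b(h)=\int_{K_b}\Phi(b\cdot(kh))\,dk .
\]
If $\Phi$ has $Z$-character $\psi(z)$, then $\Psi_b$ and $\Delta_b$ have $Z$-character $\psi(b^{\chi_i}z)$.

We first bound $\Psi_b$. The conjugate $b\cdot K_b$ contains $\exp(b^{-1}\Z_b\xi)$. By Lemma \ref{lem:hecke},
\[
 \|\Psi_b\|_2\le\|\Pi_b\Phi\|_2\le\|\Phi^N\|_2+O(P'^CP^{-\delta}).
\]
Averaging over $\exp(\Z_q\xi)\subset N(\A)$ does not change $\Phi^N$. This group leaves the second factor of $\Phi$ invariant, and its conjugate by $e_i(q)$ contains $\exp(q^{-1}\Z_q\xi)$. Therefore $\|\Phi^N\|_2\le\|\Pi_q\varphi\|_2\ll Q^CP'^{-\delta}$. Applying \eqref{eq:base} to $|\Psi_b|^2$, we see that the $\Psi_b$ contribute $O(Q^CP'^{-\delta})$ to \eqref{eq:goal}.

For $\Delta_b$, expand $(\E_b\Delta_b)^r$ and group the terms by the $O(P^{\chi_i})$ values of $b_1^{\chi_i}+\dots+b_r^{\chi_i}$. Cauchy--Schwarz gives
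\[
 |\E_b\Delta_b|^{2r}\ll P^{\chi_i}\,\E_{b_1,\dots,b_{2r}}\,1_{\sum_{j\le r}b_j^{\chi_i}=\sum_{j>r}b_j^{\chi_i}}\prod_{j\le r}\Delta_{b_j}\prod_{j>r}\overline{\Delta_{b_j}} .
\]
(A similar device for removing a central character appears in \cite{HLL}.) Each product on the right is $Z(\A)$-invariant, so \eqref{eq:base} applies to it. If some $b_j$ occurs only once, the product has integral zero, as one sees by integrating over $K_{b_j}$ first. The other tuples have proportion $O((\log P/P)^r)$. Hence $\E_{\mathbf b'}|\E_b\Delta_b(h)|^{2r}\ll P^{-1/2}$. This bounds \eqref{eq:goal} and completes the proof of Proposition \ref{prop:multi}.\qed

\section{Equidistribution on the torsor}\label{sec:equi}

We return to the notation of Section \ref{sec:param}.

\begin{theorem}\label{thm:equi}
For $f\in C_c(\Omega)$ and interior $s$, we have $\mu_s(f)\to\omega(f)$.
\end{theorem}

By Lemma \ref{lem:average}, the measures $\lambda_s$ on $\Omega\times[U]$ are locally bounded. Let $\lambda$ be any vague limit along interior $s$. As $[U]$ is compact, $\lambda$ projects to $\omega$. Write $\nu_y$, $y\in\Omega$, for its conditional probability measures on $[U]$.

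The $\lambda_s$ are restrictions of measures invariant under the diagonal action of $U(\A)$. By Fubini's theorem, for each $p$ and almost every $y$,
\begin{equation}\label{eq:equiv}
 \nu_{gy}=g\nu_y\quad\text{for almost all $g\in U(\Q_p)$ with }gy\in\Omega .
\end{equation}
We shall show that almost every $\nu_y$ is the invariant measure.

\begin{lemma}\label{lem:first}
For almost every $y$, the image of $\nu_y$ on $[\bU]$ is the invariant measure.
\end{lemma}

\begin{proof}
Let $\varphi$ be a function on $[\bU]$ of mean zero and finite complexity. Let $f=f_\infty\prod_{p\le R}f_p$ be as in the proof of Lemma \ref{lem:average}. We must show $\lambda_s(f\otimes\varphi)\to0$.

Enlarge $R$, with $f_p=1$ at the new primes. Comparing the two kinds of admissible weights in Proposition \ref{prop:densities}(2), we see that the $a$ with $p^2\mid|a|$ for some $p>R$ contribute arbitrarily little to \eqref{eq:unfold} if $R$ is large. We discard them. By Lemma \ref{lem:average}, at another arbitrarily small cost we may assume that the $f_p$, $p\le R$, have compact support in $Y^\circ(\Q_p)$.

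For the remaining $a$, let $\gamma_p=c_i$ if $p>R$ and $p\mid a_i$, and let all other components of $\gamma$ be $1$. Put $h(a)=a\gamma a^{-1}$. By Lemma \ref{lem:local} and \eqref{eq:coset}, we have $u(y_p)\in K_ph(a)_p$ for $p>R$ and $y_p\in\Omega_p\cap Y_a$. So the summand in \eqref{eq:unfold} is $\prod_{p>R}\sigma_p(a)$ times the value at $h(a)$ of an integral of translates of $\varphi$.

This integral is a function of mean zero, invariant under $K_p$ for $p>R$. It depends continuously, with compact support, on $(a/A,a)\in\T(\R)\times\prod_{p\le R}\T(\Q_p)$. By a partition of unity and Proposition \ref{prop:densities}(2), it suffices to show
\begin{equation}\label{eq:twisted}
 \sum_ag(a/A)w(a)\varphi_1(h(a))=o(|A|).
\end{equation}
Here $g\in C_c^\infty(\T(\R))$, the weight $w$ is admissible and includes the conditions $p^2\nmid|a|$ for $p>R$, and $\varphi_1$ is a fixed function of mean zero and finite complexity.

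Take $i_1,\dots,i_k$ from Proposition \ref{prop:multi} for $\bU$. As in \cite{MR}, we restrict to integers with prime factors in prescribed ranges, namely
\[
 J_\nu=[\exp(L^{1/(2\nu+4)}),\exp(L^{1/(2\nu+3)})].
\]
By the upper bound sieve, the $a_{i_\nu}$ without a prime factor in $J_\nu$ have density $O(L^{-\delta})$. They are negligible by Proposition \ref{prop:densities}(3). For the other $a$, let $b_\nu$ be the least prime in $J_\nu$ dividing $a_{i_\nu}$, and write $a=t\prod_\nu e_{i_\nu}(b_\nu)$. Fix $t$ and dyadic sizes $P_\nu$. Then $h(a)$ arises by inserting the $b_\nu$ into a datum of size $O(L)$, and the sizes satisfy the hypotheses of Proposition \ref{prop:multi}.

The minimality conditions restrict each $b_\nu$ individually. Apply Mellin inversion to $g$, use \eqref{eq:separate} at the primes dividing $R!|t|$, and use \eqref{eq:expand} at the $b_\nu$. In \eqref{eq:expand}, a character modulo a prime factor of $a_i$ is never evaluated at $a_i$. We therefore obtain a combination of separable weights, of total mass $O(\hs(t))$. By Proposition \ref{prop:multi}, the sum over $\mathbf b$ is $O(\hs(t)P_1\cdots P_k\,P_k^{-c})$. Summing over $t$ by \eqref{eq:M1}, and then over the sizes, gives $O(|A|L^C\exp(-L^\delta))$. This proves \eqref{eq:twisted}.
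\end{proof}

Next we need a local estimate. Let $N$ be a normal $\Q$-subgroup of $U$, not necessarily $S$-stable, such that $U'=U/N$ has centre $Z\cong\mathbb G_a$. Define $K_p\subset U'(\Q_p)$ by any basis. Let $\mathcal H\subset L^2([U'])$ be the space on which $Z(\A)$ acts by a fixed nontrivial character $\psi$ of $[Z]$. For large $p$, the kernel of $\psi_p$ is $\Z_p$. Let $\Omega_{p,i}\subset\Omega_p$ be defined by $p\mid a_i$ and $p^2\nmid|a|$. Its volume is $\asymp1/p$.

\begin{lemma}\label{lem:move}
Let $p$ be large, and let $F\in\mathcal H$ be fixed by $K_p$.
\begin{enumerate}
\item If $g\in U'(\Q_p)\smallsetminus K_pZ(\Q_p)$, then $\|gF-F\|\gg\|F\|$.
\item Suppose that $N$ contains all $U_y$ but is not tame. Then there are an index $i$ and a set $\mathcal P$ of primes of positive density such that, for $p\in\mathcal P$,
\[
 \E\,\|\vartheta_N(y,y')F-F\|\gg\|F\| .
\]
Here $y$ is random in $\Omega_{p,i}$, and $y'$ is random in $\Omega_p\cap Y_{a(y)}$.
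\end{enumerate}
The implied constants are independent of $p$, $g$ and $F$.
\end{lemma}

\begin{proof}
(1) Let $Z_j$ be the upper central series, and take $j\ge2$ minimal with $g\in K_pZ_j(\Q_p)$. We may assume $g\in Z_j(\Q_p)$. The commutator embeds $Z_j/Z_{j-1}$ linearly in $\Hom(U',Z_{j-1}/Z_{j-2})$, and this map stays injective modulo large $p$. So for some $k\in K_p$, the element $[g,k]\in Z_{j-1}(\Q_p)$ is not integral modulo $Z_{j-2}$. Moreover, $\|[g,k]F-F\|\le2\|gF-F\|$. Iteration leads to a nonintegral $z\in Z(\Q_p)$. Replacing the last $k$ by a power, we can arrange $|\psi_p(z)-1|\ge1$.

(2) For some $i$, the map $\vartheta_N$ has a pole along a geometric component $\Delta$ of the smooth divisor $a_i=0$ in $Y^{(i)}\times_{\T^{(i)}}Y^{(i)}$. Let $\mathcal P$ consist of the primes that split completely in a field of definition of $\Delta$. Since $\sigma_p\ll1$, the law of $(y,y')$ has density $\gg p$ on the integral points with $v_p(a_i)=1$. By Lang--Weil, $(y,y')$ reduces to any fixed dense open subset of $\Delta$ with probability $\gg1$.

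If the pole persists modulo $Z$, then (1) applies on this event. Otherwise, near the generic point of $\Delta$, the map $\vartheta_N$ is a regular map times a central element $z=\epsilon a_i^{-l}$, with $l\ge1$ and $\epsilon$ a unit. On a residue disc, take $a_i=px$ as one coordinate and fix the others. The map $x\mapsto p^lz$ on $\Z_p^\times$ has unit derivative and is at most $l$-to-one. So $p^lz$ has bounded density, and $|\psi_p(z)-1|\gg1$ with probability $\gg1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
We show, by induction on $\dim U/N$, that almost every $\nu_y$ has invariant image on $[U']$, where $U'=U/N$ and $N$ is any normal $\Q$-subgroup. By Lemma \ref{lem:first}, we may assume that $N$ does not contain $E$, so it is not tame.

It suffices to test $\nu_y$ against continuous functions with a central character. If this character is trivial on the adelic points of a central line, the induction hypothesis applies. Otherwise the centre $Z$ has dimension one, and the function lies in a space $\mathcal H$ as above. For continuous $\varphi\in\mathcal H$, induction for $U'/Z$ gives
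\[
 |\nu_y(\varphi)|\le\nu_y(|\varphi|)=\int|\varphi|\le\|\varphi\|_2 .
\]
Hence $\nu_y(\varphi)=\langle\varphi,F_y\rangle$ for a measurable map $y\mapsto F_y$ into the unit ball of $\mathcal H$. It satisfies $F_{gy}=gF_y$ in the sense of \eqref{eq:equiv}. We must show that $F_y=0$ almost everywhere.

Suppose first that $N$ fails to contain some stabilizer. Then it contains $U_{y_p}$ only for $y_p$ in a proper closed subset. The set of $g$ in \eqref{eq:equiv} has positive measure and, up to null sets, is stable under right translation by $U_{y_p}(\Q_p)$. Comparing $g$ with its translates shows that this group fixes $F_y$. For large $p$, its image in $U'(\Q_p)$ contains an element outside $K_pZ(\Q_p)$, or else a central $z$ with $|\psi_p(z)-1|\ge1$. Let $F_{y,p}$ be the $K_p$-average of $F_y$. Lemma \ref{lem:move}(1) gives $\|F_{y,p}\|\ll\|F_{y,p}-F_y\|$. As $F_{y,p}\to F_y$ for $p\to\infty$, we get $F_y=0$.

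In the remaining case, take $i$ and $\mathcal P$ from Lemma \ref{lem:move}(2). Restrict $y_\infty$ to a compact set of positive measure, and normalize $\omega$ to a probability measure. Given $\epsilon>0$, choose a simple function $F'$ of finitely many coordinates such that $D(y)=\|F_y-F'_y\|$ has mean less than $\epsilon$. We may assume that its values are $K_p$-fixed for all large $p$.

The events $y_p\in\Omega_{p,i}$ are independent and have probabilities $\asymp1/p$. Bessel's inequality gives
\[
 \sum_{p>R_0}\frac1p\,\big|\E(D\mid y_p\in\Omega_{p,i})-\E D\big|^2<\infty .
\]
So there are arbitrarily large $p\in\mathcal P$ with $\E(D\mid y_p\in\Omega_{p,i})<2\epsilon$. Condition on this event, and obtain $y'$ from $y$ by resampling $y_p$ in its fibre. Then $y'$ has the same law as $y$. Almost surely, $F'_{y'}=F'_y$ and $F_{y'}=\vartheta_N(y_p,y'_p)F_y$. Since $F'_y$ is independent of $(y_p,y_p')$, Lemma \ref{lem:move}(2) yields
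\[
 \E\|F'_y\|\ll\E\|\vartheta_N(y_p,y'_p)F'_y-F'_y\|\le4\epsilon .
\]
Letting $\epsilon\to0$ gives $F_y=0$ and completes the induction.

Thus $\lambda_s(f\otimes\varphi)\to\omega(f)\int\varphi$ for all $f$ and $\varphi$. Fix $0\le f_1\in C_c(\Omega)$ equal to one near the support of $f$. Given $\epsilon>0$, choose a neighbourhood $\mathcal U$ of $1$ in $U(\A)$ with $|f(hy)-f(y)|\le\epsilon f_1(hy)$ for $h\in\mathcal U$. Take $\varphi\ge0$ of integral one, supported in the image of $\mathcal U$. Then
\[
 |\mu_s(f)-\lambda_s(f\otimes\varphi)|\le\epsilon\lambda_s(f_1\otimes\varphi)\longrightarrow\epsilon\,\omega(f_1).\qedhere
\]
\end{proof}

\section{The leading constant}

It remains to integrate over $s$. Let $\ZZ$ and $g$ be as in Theorem \ref{main}, with $g\ge0$, and put $L=3\log B$. Let $\mu_s'$ be obtained from $\mu_s$ by omitting the points above $\ZZ$.

The closure of a thin set in $X(\A)$ has Tamagawa measure zero. This is clear for a proper subvariety. The image of a cover of degree at least two misses a fixed positive proportion of $X(\F_p)$ for a set of primes of positive density \cite[Theorem 3.6.2]{Ser}; compare \cite{BL}. So Theorem \ref{thm:equi} holds for $\mu_s'$ as well.

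Real metrics on the chosen line bundles give a proper continuous map $l:Y(\R)\to\mathfrak a$ with $l(ty)=\log|t|+l(y)$ for $t\in T_X(\R)$. Choose $0\le\theta\in C_c(\mathfrak a)$ of integral one. On $\Omega$, put $f(y)=\theta(l(y_\infty))g(\pi(y))$ and $H(y)=\prod_vH_v(y_v)$. The parameterization in Section \ref{sec:param} gives
\begin{equation}\label{eq:count}
 \sum_{\substack{x\in X(\Q)\smallsetminus\ZZ\\H(x)\le B}}g(x)=2^{-\rho}\int_{\mathfrak a}e^{\kappa(s)}\mu_s'\big(f\,1_{H\le Be^{-\kappa(s)}}\big)\,ds .
\end{equation}

The integrand vanishes unless $\kappa(s)\le\log B+C$. Since the $a_i$ are nonzero integers, it also vanishes unless all $s(D_i)\ge-C$. By \eqref{eq:K}, we then have $s(D_i)\le L/2$. The integral of $e^{\kappa(s)}$ over the non-interior part of this region is $O(BL^{\rho-3/2})$. Only generic $a$ occur in $\mu_s'$, so by Lemma \ref{lem:average} this part contributes $O(BL^{\rho-3/2}(\log L)^C)$ to \eqref{eq:count}.

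On the interior part we replace $\mu_s'$ by $\omega$. By homogeneity, the level sets of $H$ are $\omega$-null, so the convergence is uniform in the height cutoff. The error is $o(BL^{\rho-1})$. Uniformly for $y$ in the support of $f$,
\[
 \int_{s\text{ interior},\ e^{\kappa(s)}\le B/H(y)}e^{\kappa(s)}\,ds\sim\alpha(X)\frac{B(\log B)^{\rho-1}}{H(y)} .
\]
Finally, we integrate along the fibres of $\pi$ using \eqref{eq:tam}. The real fibre contributes $2^\rho$, and the fibre at $p$ contributes $\vol T_X(\Z_p)=(1-1/p)^\rho$. Therefore
\[
 2^{-\rho}\int_\Omega fH^{-1}\,d\omega=\int_{X(\A)}g\,d\tau_H ,
\]
and Theorem \ref{main} follows.\qed

\begin{thebibliography}{BBDG}
\bibitem[BD]{BD} S. Baier, U. Derenthal, \emph{Quadratic congruences on average and rational points on cubic surfaces}, arXiv:1205.0373.
\bibitem[BT]{BT} V. Batyrev, Yu. Tschinkel, \emph{Manin's conjecture for toric varieties}, J. Algebraic Geom. 7 (1998).
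\bibitem[BBDG]{BBDG} V. Blomer, J. Br\"udern, U. Derenthal, G. Gagliardi, \emph{The Manin--Peyre conjecture for smooth spherical Fano threefolds}, arXiv:2203.14841.
\bibitem[BBD]{BBD} R. de la Bret\`eche, T. Browning, U. Derenthal, \emph{On Manin's conjecture for a certain singular cubic surface}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).
\bibitem[BL]{BL} T. Browning, D. Loughran, \emph{Sieving rational points on varieties}, Trans. Amer. Math. Soc. 371 (2019).
\bibitem[CLT]{CLT} A. Chambert-Loir, Yu. Tschinkel, \emph{On the distribution of points of bounded height on equivariant compactifications of vector groups}, Invent. Math. 148 (2002).
\bibitem[DL]{DL} U. Derenthal, D. Loughran, \emph{Equivariant compactifications of two-dimensional algebraic groups}, arXiv:1212.3518.
\bibitem[DRS]{DRS} W. Duke, Z. Rudnick, P. Sarnak, \emph{Density of integer points on affine homogeneous varieties}, Duke Math. J. 71 (1993).
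\bibitem[FK]{FK} \'E. Fouvry, J. Kl\"uners, \emph{On the $4$-rank of class groups of quadratic number fields}, Invent. Math. 167 (2007).
\bibitem[FMT]{FMT} J. Franke, Yu. Manin, Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).
\bibitem[FI]{FI} J. Friedlander, H. Iwaniec, \emph{The polynomial $X^2+Y^4$ captures its primes}, Ann. of Math. 148 (1998).
\bibitem[GT1]{GT} B. Green, T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).
\bibitem[GT2]{GTM} B. Green, T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. 175 (2012).
\bibitem[HLL]{HLL} W. He, T. Lakrec, E. Lindenstrauss, \emph{Equidistribution of affine random walks on some nilmanifolds}, arXiv:2103.06670.
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The size of Selmer groups for the congruent number problem}, Invent. Math. 111 (1993).
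\bibitem[Hoo]{Hoo} C. Hooley, \emph{On the distribution of the roots of polynomial congruences}, Mathematika 11 (1964).
\bibitem[LR]{LR} C. Le Rudulier, \emph{Points alg\'ebriques de hauteur born\'ee sur une surface}, Bull. Soc. Math. France 147 (2019).
\bibitem[MR]{MR} K. Matom\"aki, M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016).
\bibitem[Pey1]{Pey95} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995).
\bibitem[Pey2]{Pey03} E. Peyre, \emph{Points de hauteur born\'ee, topologie ad\'elique et mesures de Tamagawa}, J. Th\'eor. Nombres Bordeaux 15 (2003).
\bibitem[Pey3]{Pey21} E. Peyre, \emph{Beyond heights: slopes and distribution of rational points}, in Lecture Notes in Math. 2276 (2021).
\bibitem[Ros]{Ros} M. Rosenlicht, \emph{Questions of rationality for solvable algebraic groups over nonperfect fields}, Ann. Mat. Pura Appl. 61 (1963).
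\bibitem[Sal]{Sal} P. Salberger, \emph{Tamagawa measures on universal torsors and points of bounded height on Fano varieties}, Ast\'erisque 251 (1998).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Topics in Galois theory}, 2nd ed., A K Peters, 2008.
\bibitem[ST]{ST} J. Shalika, Yu. Tschinkel, \emph{Height zeta functions of equivariant compactifications of unipotent groups}, arXiv:1501.02399.
\bibitem[TTT]{TTT} R. Takloo-Bighash, S. Tanimoto, Yu. Tschinkel, \emph{Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.
\bibitem[TT]{TT} S. Tanimoto, Yu. Tschinkel, \emph{Height zeta functions of equivariant compactifications of semi-direct products of algebraic groups}, arXiv:1104.0266.
\bibitem[Wan]{Wang} V. Y. Wang, \emph{Asymptotic growth of translation-dilation orbits}, Adv. Math. (2025).
\end{thebibliography}

\end{document}
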